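\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{chngcntr}
\usepackage{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\shO}{\mathscr{O}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\Mmod}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\derR}{\mathbf{R}}
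\newcommand{\bp}{\mathbf{p}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Effective weak positivity for mixed Hodge modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nef and big line bundle on a smooth projective $n$-fold $X$. We show that, for every mixed Hodge module on $X$, the duals of all tensor powers of the Kodaira-Spencer kernels become generically generated after twisting by $\omega_X\otimes L^{n+1}$. The exponent is optimal. In the pure case these duals also satisfy the sharp $L^2$ extension theorem.
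\end{abstract}

\maketitle

\subsection{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge1$. Since the work of Zuo \cite{Zuo} and Brunebarbe \cite{Br1}, the semi-positivity theorems of Griffiths, Fujita and Kawamata have been understood as instances of the negativity of kernels of Kodaira-Spencer maps. For a mixed Hodge module $M$ on $X$, with underlying filtered left $\mathscr{D}_X$-module $(\Mmod,F_\bullet)$, these kernels are
\[
K_p(M):=\ker\big(\theta_p\colon \gr^F_p\Mmod\longrightarrow \gr^F_{p+1}\Mmod\otimes\Omega^1_X\big).
\]
Popa and Wu \cite[Theorem A]{PW} proved that $K_p(M)^\vee$ is weakly positive when $M$ is pure with strict support $X$, and asked for a link between this result and vanishing theorems. Weak positivity has since been extended to tame harmonic bundles by Brunebarbe \cite{Br2}, and to admissible variations of mixed Hodge structure by Fujino-Fujisawa \cite[Theorem 3.3]{FF}. All of these statements are asymptotic: they produce sections of twisted symmetric powers of an unspecified degree, depending on the coefficients.

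Here we show that a single twist, the one appearing in Fujita's conjecture, works for all $M$ and in every degree. Let $U\subseteq X$ be the largest open set on which $\Mmod$ is a vector bundle, and $U_p\subseteq U$ the dense open set on which $\theta_p$ has maximal rank. We write $\Bp(L)$ for the augmented base locus of a big line bundle $L$. It is a proper closed subset, empty if $L$ is ample.

\begin{introthm}\label{thm:A}
Let $M$ be a mixed Hodge module and $L$ a nef and big line bundle on $X$. For all $p$ and all $s\ge1$, the sheaf
\[
\big(K_p(M)^{\otimes s}\big)^\vee\otimes\omega_X\otimes L^{n+1}
\]
is generated by global sections at every point of $U_p\smallsetminus\Bp(L)$.
\end{introthm}

This implies that $K_p(M)^\vee$ is weakly positive over $U_p$, and is strictly stronger. On $\PP^n$, for instance, it says that $K_p(M)^\vee$ itself is generically generated, whereas even an ample vector bundle on $\PP^2$ need not have sections \cite[Example 6.3.17]{Laz}. The exponent $n+1$ cannot be lowered, and $U_p$ cannot be replaced by $U$; see Section \ref{general}.

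In the setting of Zuo's theorem there is a statement valid at all points. Suppose that $\bV$ is an admissible variation of mixed Hodge structure on the complement of a simple normal crossings divisor $D$. Let $\shE_p=\gr^F_p\cV^{\ge0}$ be the graded pieces of its Deligne extension, and put
\[
Q_p(\bV):=\coker\big(\theta_p^t\colon \shE_{p+1}^\vee\otimes T_X(-\log D)\longrightarrow\shE_p^\vee\big).
\]
This sheaf surjects onto the dual of every subbundle of $\shE_p$ killed by $\theta_p$. The next result is therefore an effective form of the nefness of such duals.

\begin{introthm}\label{thm:B}
If $\bV$ has unipotent local monodromies along $D$ and $L$ is ample, then $Q_p(\bV)^{\otimes s}\otimes\omega_X\otimes L^{n+1}$ is globally generated for all $p$ and all $s\ge1$.
\end{introthm}

We also treat harmonic bundles, where the generation statement has a local counterpart with sharp constant.

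\begin{introthm}\label{thm:C}
Let $(E,\theta,h)$ be a harmonic bundle on a dense Zariski open set $U\subseteq X$. Let $\shA$ be a coherent sheaf on $X$ such that $\shA|_U$ is a subbundle of $E$ killed by $\theta$. Assume that, away from a closed subset of codimension at least two in $X$, local sections of $\shA$ have locally bounded norm.

\noindent
(1) If $L$ is nef and big and $s\ge1$, then $(\shA^{\otimes s})^\vee\otimes\omega_X\otimes L^{n+1}$ is generated by global sections at every point of $U\smallsetminus\Bp(L)$.

\noindent
(2) Let $\mathbb{B}\hookrightarrow X$ be a holomorphic embedding of the unit ball of $\mathbb{C}^n$ with center in $U$, and let $\mu$ be Lebesgue measure. Every vector $e$ in the fiber of $\shA^\vee$ at the center extends to a holomorphic section $\sigma$ of $\shA^\vee$ on $\mathbb{B}$ with
\[
\frac1{\mu(\mathbb{B})}\int_{\mathbb{B}}|\sigma|^2\,d\mu\le|e|^2 .
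\]
\end{introthm}

By \cite[Theorems 1.3 and 1.4]{Br2}, the boundedness hypothesis holds for the sheaves attached there to tame harmonic bundles, and for $K_p(M)$ when $M$ is pure with strict support $X$ (use the morphism \eqref{compare} below). Part (2) then says that $K_p(M)^\vee$ has the minimal extension property of \cite{HPS} for every $p$.

The closest earlier results concern the lowest piece of the Hodge filtration, which corresponds by duality to the top value of $p$. For that piece, uniform generation of tensor powers with $L$ very ample appears in the work of Schnell \cite{Schnell} and Popa \cite{Popa}. Generation criteria in terms of log canonical centers are due to Kawamata \cite{Kaw} and Wu \cite{Wu}, and the minimal extension property to Schnell-Yang \cite{SY}. For constant coefficients and ample $L$, Theorem \ref{thm:A} is Fujita's freeness conjecture, recently proved by OpenAI \cite{OAI}. We use the method of that paper in Section \ref{isolating}.

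The arguments for the lowest piece rest on Kodaira-type vanishing, or Nakano semi-positivity, for the sheaf in question. Neither is available for $K_p(M)^\vee$ in general. Our starting point is that $Q_p(\bV)$ is the \emph{top} cohomology sheaf of a complex which does satisfy vanishing, and that this is enough to lift sections from an isolated non-klt point. We prove this in Section \ref{nc} and deduce Theorem \ref{thm:A} in Section \ref{general}. In particular the theorem of Popa and Wu follows from a vanishing theorem, without appeal to earlier semi-positivity results. Section \ref{harmonic} contains the analytic version of the same idea.

\subsection{Background material}\label{background}
This section fixes terminology and lists the results from Hodge theory that we use.

\noindent
{\bf Weak positivity and multiplier ideals.}
Write $\widehat S^k$ for the reflexive hull of the $k$-th symmetric power. Weak positivity of a torsion-free sheaf $\shF$ over an open set means that, given an integer $\alpha>0$ and an ample $H$, some $\widehat S^{\alpha\beta}\shF\otimes H^\beta$ with $\beta>0$ is generated by global sections over that set. The sheaf $\widehat S^{s}(K_p(M)^\vee)$ is a direct summand of $(K_p(M)^{\otimes s})^\vee$. Theorem \ref{thm:A} with $L$ ample thus gives weak positivity over $U_p$, with any $\beta$ for which $H^\beta\otimes\omega_X^{-1}\otimes L^{-n-1}$ is globally generated. Such a $\beta$ is independent of $\alpha$, $p$ and $M$.

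We denote multiplier ideals by $\cJ$, as in \cite[Chapter 9]{Laz}.

\begin{definition}
A line bundle $N$ \emph{isolates} a point $x\in X$ if there is an effective $\QQ$-divisor $\Delta$ such that $N-\Delta$ is ample and $x$ is an isolated point of the zero locus of $\cJ(\Delta)$.
\end{definition}

\noindent
{\bf Mixed Hodge modules and logarithmic Higgs bundles.}
Mixed Hodge modules are algebraic. Variations of mixed Hodge structure are rational and graded-polarizable, with quasi-unipotent local monodromies. On a smooth variety, the mixed Hodge modules whose $\mathscr{D}$-module is a vector bundle are the admissible variations \cite[Theorem 3.27]{Saito}. Admissibility is preserved by pull-back and tensor product \cite{Kas}.

Let $D$ be a simple normal crossings divisor and $j\colon U=X\smallsetminus D\hookrightarrow X$. Let $\bV$ be an admissible variation on $U$, with flat bundle $\cV$ and complex local system $\mathbb{V}$. The Deligne extension $\cV^{\ge0}$, whose residues have eigenvalues in $[0,1)$, is filtered by the subbundles $\cV^{\ge0}\cap j_*F_p\cV$. Setting $\shE=\bigoplus_p\shE_p=\gr^F\cV^{\ge0}$, we get an $\shO_X$-linear complex in degrees $0,\dots,n$,
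\[
\Dol(\shE):=\big[\shE\xrightarrow{\ \theta\ }\shE\otimes\Omega^1_X(\log D)\longrightarrow\cdots\longrightarrow\shE\otimes\Omega^n_X(\log D)\big].
\]
The logarithmic de Rham complex of $\cV^{\ge0}$ is filtered quasi-isomorphic to the de Rham complex of the mixed Hodge module $j_*\bV$ \cite[3.11]{Saito}. Taking the lowest cohomology of the graded pieces gives
\begin{equation}\label{kernel}
K_p(j_*\bV)\simeq\ker\big(\shE_p\to\shE_{p+1}\otimes\Omega^1_X(\log D)\big)=Q_p(\bV)^\vee .
\end{equation}
Strictness of the direct image to a point \cite[Theorem 2.14]{Saito} gives
\begin{equation}\label{degeneration}
\dim\HH^i\big(X,\Dol(\shE)\big)=\dim H^i(U,\mathbb{V}).
\end{equation}
We may also apply \eqref{degeneration} to $\bV\otimes\mathbb{L}$, where $\mathbb{L}$ is a complex local system of rank one and finite order. Indeed, $\mathbb{L}$ is a summand of the complexification of a rational local system with finite monodromy, viewed as a variation of type $(0,0)$.

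Finally, we use the following standard fact; see \cite[\S4]{PW}.

\begin{lemma}\label{lattice}
A locally free extension of $\cV$ with logarithmic connection, whose residues have non-negative eigenvalues, is contained in $\cV^{\ge0}$.
\end{lemma}

\subsection{Isolating a point}\label{isolating}
This section involves no Hodge theory. Its purpose is the following statement.

\begin{proposition}\label{isolate}
If $L$ is nef and big and $x\notin\Bp(L)$, then $L^{n+1}$ isolates $x$.
\end{proposition}

The method is that of \cite{OAI}. The exponential functional, the use of flags, and the comparison of a first variation with the Brunn-Minkowski inequality all come from there. We give a complete argument because we need the divisor $\Delta$, rather than a section of the adjoint bundle, and because our $L$ need not be ample.

For $n=1$ one takes $\Delta=x$, so let $n\ge2$. Put $R_m=H^0(X,L^m)$ and $\nu_m=\dim R_m\sim (L^n)m^n/n!$. Fix an integer $a>0$ and a linear equivalence $aL\sim H+F$, where $F$ is effective, $x\notin \Supp F$, and $H+jL$ is very ample for all $j\ge0$.

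Suppose that $\fa$ is the base ideal of a nonzero subspace of $R_k$, and that $\gamma>0$ is a rational number, such that
\begin{equation}\label{goal}
\gamma k<n+1\quad\text{and}\quad x\text{ is an isolated zero of }\cJ(\fa^\gamma).
\end{equation}
An average of general members of the linear system gives $\Delta\sim_\QQ\gamma kL$ with $\cJ(\Delta)=\cJ(\fa^\gamma)$ \cite[Proposition 9.2.26]{Laz}. Then $\Delta+\eps F$ proves the Proposition for small rational $\eps>0$. For the rest of the section we therefore assume that \emph{no pair $(\fa,\gamma)$ satisfies \eqref{goal}}, and we derive a contradiction.

\noindent
{\bf The functional.}
Let $\Val_y$ be the set of quasi-monomial valuations, the trivial one included, whose center on $X$ (a closed subvariety) contains $y$. Let $A(v)$ be the log discrepancy; see \cite{JM}. For $c>0$ define
\[
\Phi_m(c,v)=e^{A(v)}\min_{(s_i)}\sum_{i=1}^{\nu_m}e^{-cv(s_i)},\qquad
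\Phi_m(c,y)=\inf_{v\in\Val_y}\Phi_m(c,v)\le\nu_m,
\]
where $(s_i)$ runs over the bases of $R_m$. The minimum is attained by every basis compatible with the filtration defined by $v$. Both functions are non-increasing in $c$. In the next two lemmas $m\ge a$, and $c$ is rational with $cm<n+1$.

\begin{lemma}\label{minimizer}
The function $y\mapsto\Phi_m(c,y)$ is Zariski lower semicontinuous. Moreover, $\Phi_m(c,x)=\Phi_m(c,v)$ for some $v\in\Val_x$ whose center has positive dimension.
\end{lemma}

\begin{proof}
For a complete flag $W$ in $R_m$, let $\fb_i$ be the base ideal of its $i$-dimensional member, and set
\[
f(v,W)=A(v)+\log\sum_{i=1}^{\nu_m}e^{-cv(\fb_i)},\qquad f(y,W)=\inf_{v\in\Val_y}f(v,W)\le\log\nu_m.
\]
Then $\log\Phi_m(c,v)=\min_Wf(v,W)$. For a probability vector $\bp=(p_1,\dots,p_{\nu_m})$, put $\Ent(\bp)=-\sum p_i\log p_i$ and $\ell(\bp)=A(v)-c\sum p_iv(\fb_i)$. Gibbs' variational formula and the minimax theorem give
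\[
f(\tau v,W)=\max_{\bp}\big(\Ent(\bp)+\tau\ell(\bp)\big),\qquad
\inf_{\tau>0}f(\tau v,W)=\max_{\ell(\bp)\ge0}\Ent(\bp),
\]
with $\max\emptyset=-\infty$.

Given $\lambda<\lambda'\le\log\nu_m$, choose a finite set $P$ of rational probability vectors whose convex hull contains $\{\Ent\ge\lambda'\}$ and is contained in $\{\Ent>\lambda\}$. Let $q$ be a common denominator, and put $\fa_W=\sum_{\bp\in P}\prod_i\fb_i^{qp_i}$. This is the base ideal of a subspace of $R_{qm}$. The inequality $A(v)<\frac cq v(\fa_W)$ means that $\ell<0$ on $P$, so the formulas above yield
\begin{equation}\label{sandwich}
f(v,W)<\lambda\ \Longrightarrow\ A(v)<\tfrac cq\,v(\fa_W)\ \Longrightarrow\ \inf_{\tau>0}f(\tau v,W)<\lambda'.
\end{equation}
Log canonicity is a Zariski open condition in families (\cite[\S3]{DK}, \cite[\S9.5.D]{Laz}). Hence the pairs $(y,W)$ such that $(X,\fa_W^{c/q})$ is not log canonical at $y$ form a closed set. By \eqref{sandwich} it lies between $\{f<\lambda\}$ and $\{f<\lambda'\}$. Varying $\lambda$ and $\lambda'$, we see that $f(y,W)$ is lower semicontinuous. As the flag variety is projective, $\log\Phi_m(c,y)=\min_Wf(y,W)$ is attained, and is lower semicontinuous in $y$.

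Now fix $W$ with $f(x,W)=\log\Phi_m(c,x)$, and take a log resolution of $\prod\fb_i$. Consider the valuations that are monomial with respect to its normal crossings divisor, and whose center on $X$ strictly contains $\{x\}$. They form a finite union of closed cones, since passing to a face enlarges the center. On these cones $f(\cdot,W)$ is continuous, and it is at least $A$ because $\fb_{\nu_m}$ is trivial at $x$. It therefore attains a minimum $\lambda'\le\log\nu_m$. Retraction to the log resolution preserves the numbers $v(\fb_i)$, does not increase $A(v)$, and does not shrink the center \cite[\S\S4--5]{JM}. Thus $f(v,W)\ge\lambda'$ for all $v\in\Val_x$ with positive-dimensional center.

If $f(x,W)<\lambda'$, choose $\lambda$ strictly between the two. By \eqref{sandwich}, the pair $(X,\fa_W^{c/q})$ is not log canonical at $x$, but is log canonical on a punctured neighborhood. Then $\fa_W$, with $\gamma$ slightly smaller than $c/q$, satisfies \eqref{goal}. This was excluded, so $f(x,W)=\lambda'$, which proves the second assertion.
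\end{proof}

\begin{lemma}\label{variation}
For each $\delta\in(0,1)$ there is an integer $C$, independent of $m$ and $c$, such that if $\Phi_m(c,x)<\nu_m$, then
\[
c(1-\delta)\sum_{0\le j<m-C}\Phi_j(c,x)\le\Big(1+\frac c2\Big)\Phi_m(c,x).
\]
\end{lemma}

\begin{proof}
Take $v$ as in Lemma \ref{minimizer}. It is nontrivial, so its center $Z$ has dimension $d$ with $0<d<n$. On a smooth projective model $Y\to X$, it is monomial with positive weights along a stratum $S$ of a normal crossings divisor containing the exceptional locus. Choose a very general point $z\in Z$. By semicontinuity, $\Phi_m(c,z)\ge\Phi_m(c,x)$.

At a general point of $S$ over $z$, choose coordinates $y_1,\dots,y_{n-d},z_1,\dots,z_d$ on $Y$ as follows. The components of the divisor through the point are defined by some of the $y_i$. The $z_i$ are pulled back from functions on $X$ which restrict to coordinates on $Z$ centered at $z$. Trivialize $L$ near $z$. Order the monomials $y^\alpha z^\beta$ first by $v(y^\alpha)$, then by $|\beta|=\sum\beta_i$, then lexicographically.

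Let $\Gamma_j\subset\mathbb{N}^n$ be the set of smallest exponents of nonzero elements of $R_j$. Then $\#\Gamma_j=\nu_j$ and $\Gamma_j+\Gamma_k\subseteq\Gamma_{j+k}$. Write
\[
\Gamma_j(\alpha)=\{\beta:(\alpha,\beta)\in\Gamma_j\},\qquad h_j(\alpha)=\#\Gamma_j(\alpha),\qquad r_j(\alpha)=\big(d!\,h_j(\alpha)\big)^{1/d},
\]
and put $w_\alpha=e^{A(v)-cv(y^\alpha)}$. A basis with distinct smallest exponents is compatible with $v$, so $\Phi_j(c,v)=\sum_\alpha w_\alpha h_j(\alpha)$.

Giving the $z_i$ weight $\eps>0$ instead of $0$ produces $v_\eps\in\Val_z$ with $A(v_\eps)=A(v)+d\eps$. For small $\eps$, it takes the values $v(y^\alpha)+\eps|\beta|$ on a fixed basis of $R_m$ as above. Hence
\[
\Phi_m(c,v)\le\Phi_m(c,z)\le e^{d\eps}\sum_{(\alpha,\beta)\in\Gamma_m}w_\alpha e^{-c\eps|\beta|}.
\]
The outer terms agree at $\eps=0$. Differentiating there, we obtain
\begin{equation}\label{upper}
c\sum_{(\alpha,\beta)\in\Gamma_m}w_\alpha|\beta|\le d\,\Phi_m(c,v).
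\end{equation}

We now bound the left side from below. By the choice of coordinates, $h_k(0)$ is the rank of $R_k\to H^0(Z,L^k)$. Fix an integer $l\ge(1-\delta)(a+l)$. Since $Z\not\subseteq\Supp F$ we have $L^d\cdot Z\ge1$, so $H+lL$ embeds $Z$ with degree at least $l^d$. Projecting birationally onto a hypersurface in $\PP^{d+1}$, we see that the Hilbert function of $Z$ in degree $i\ge l^d$ is at least
\[
\sum_{0\le u<l^d}\binom{i-u+d}{d}\ge\frac{l^d(i-l^d)^d}{d!}.
\]
Take $i=\lfloor(k-a)/(a+l)\rfloor$. Then $kL-i(H+lL)$ has a section not vanishing at $x$, and we get
\[
r_k(0)\ge(1-\delta)(k-C_1)\quad\text{for }k>C_1:=2a+l+l^n(a+l).
\]
Since $H$ is very ample, $\Gamma_a(0)$ contains $0$ and the unit vectors. Thus $\Gamma_{na}(0)\supseteq\{0,1\}^d$.

Set $C=C_1+na$. For $j<m-C$ we have
\[
\Gamma_m(\alpha)+[0,1]^d\supseteq\big(\Gamma_j(\alpha)+[0,1]^d\big)+\big(\Gamma_{m-j-na}(0)+[0,1]^d\big).
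\]
If $h_j(\alpha)>0$, the Brunn-Minkowski inequality gives $r_m(\alpha)\ge r_j(\alpha)+(1-\delta)(m-C-j)$. Comparing a sum with an integral, we deduce
\[
(1-\delta)\sum_{j<m-C}h_j(\alpha)\le\int_0^{r_m(\alpha)}\frac{r^d}{d!}\,dr=\frac{h_m(\alpha)\,r_m(\alpha)}{d+1}.
\]
Among subsets of $\mathbb{R}_{\ge0}^d$ of volume $h_m(\alpha)$, the integral of the sum of the coordinates is smallest on the standard simplex of side $r_m(\alpha)$. Applied to $\Gamma_m(\alpha)+[0,1]^d$, this gives
\[
\sum_{\beta\in\Gamma_m(\alpha)}|\beta|+\frac d2\,h_m(\alpha)\ge\frac d{d+1}\,h_m(\alpha)\,r_m(\alpha)\ge d(1-\delta)\sum_{j<m-C}h_j(\alpha).
\]
Multiply by $cw_\alpha/d$ and sum over $\alpha$. The Lemma follows from \eqref{upper} and the inequality $\Phi_j(c,v)\ge\Phi_j(c,x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isolate}]
Consider the non-increasing function
\[
\phi(t)=\liminf_{m\to\infty}\Phi_m(t/m,x)/\nu_m\in[0,1].
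\]
We first show that $\phi(t_0)<1$ for some $t_0<n+1$.

Let $\Lambda_{m,k}$ be the space of degree $k$ Taylor terms of sections in $H^0(X,L^m\otimes\fm_x^k)$. If $k>nm/(n+1)$, the forms in $\Lambda_{m,k}$ have a common point of multiplicity at least $k/n$ in $\PP^{n-1}$. Indeed, otherwise we see by blowing up $x$ that the base ideal $\fa$ of $H^0(X,L^m\otimes\fm_x^k)$ has order $k$ at $x$, and order less than $k/n$ at all other nearby points. Then $(\fa,n/k)$ would satisfy \eqref{goal}. For such $k$, the trivial bound $\dim\Lambda_{m,k}\le\binom{k+n-1}{n-1}$ therefore improves by a factor $1-n^{1-n}+o(1)$.

Take a basis of $R_m$ compatible with $\ord_x$, and let $\xi_m$ be the average of $\min(\ord_x(s_i)/m,1)$ over it. Using $(L^n)\ge1$ and the improved bound, we find
\[
\liminf_m\xi_m=\liminf_m\frac1m\sum_{k=1}^m\Big(1-\frac1{\nu_m}\sum_{i<k}\dim\Lambda_{m,i}\Big)>\int_0^1(1-u^n)\,du=\frac n{n+1}.
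\]
The valuation $\tau\ord_x$ gives $\Phi_m(t/m,x)/\nu_m\le e^{n\tau}(1-t\tau\xi_m+t^2\tau^2/2)$. Choosing $t_0<n+1$ with $t_0\liminf\xi_m>n$, and then $\tau$ small, we get $\phi(t_0)<1$.

Next let $b=L\cdot H^{n-1}$. The log canonical threshold of a divisor is at least the inverse of its multiplicity. Hence $v(s)\le A(v)\ord_x(s)\le bjA(v)$ for $0\neq s\in R_j$ and $v\in\Val_x$, and so $\Phi_j(c,x)=\nu_j$ when $cbj\le1$. Put
\[
u_0=\frac1{b(n+1)},\qquad \eta=\big(1-\phi(t_0)\big)u_0^{n+1}>0.
\]
Let $t\in[t_0,n+1)$ be rational, and $c=t/m$. For $j\le u_0m$ we have $\Phi_j(c,x)=\nu_j$. For $u_0m<j\le m$ we have $\Phi_j(c,x)\ge\Phi_j(t/j,x)\ge(\phi(t)-o(1))\nu_j$. Consequently, for any fixed $C$,
\[
\liminf_m\frac1{m\nu_m}\sum_{j<m-C}\Phi_j(t/m,x)\ge\frac{\phi(t)+\eta}{n+1}.
\]
Apply Lemma \ref{variation} along a sequence of $m$ computing $\phi(t)<1$. This gives
\[
\frac{t(1-\delta)}{n+1}\le\frac{\phi(t)}{\phi(t)+\eta}\le\frac1{1+\eta},
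\]
which is false for $t$ close to $n+1$ and $\delta$ small.
\end{proof}

\subsection{Normal crossings case}\label{nc}
Throughout this section $D$ is a simple normal crossings divisor, and $\bV$ is an admissible variation on $X\smallsetminus D$. Theorem \ref{thm:B} follows from Proposition \ref{isolate} and the next result, which is the main step of the paper.

\begin{theorem}\label{lifting}
Let $N$ be a line bundle isolating $x\in X$. Assume that $\bV$ has unipotent monodromy along those components of $D$, if any, that pass through $x$. Then $Q_p(\bV)^{\otimes s}\otimes\omega_X\otimes N$ is generated by global sections at $x$, for all $p$ and all $s\ge1$.
\end{theorem}

\noindent
{\bf A vanishing theorem on a log resolution.}
Let $\Delta$ be a $\QQ$-divisor showing that $N$ isolates $x$. Let $\pi\colon Y\to X$ be a log resolution of $D+\Delta$ which is an isomorphism away from its support, and put $B=\lfloor\pi^*\Delta\rfloor$. Choose $k\ge2$ such that $k\Delta$ is integral and $k(N-\Delta)$ is very ample, and let $H\in|k(N-\Delta)|$ be general. Then
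\[
U':=X\smallsetminus\Supp(D+\Delta+H)
\]
is the complement in $Y$ of a simple normal crossings divisor $D_Y$.

The isomorphism $N^{-k}\simeq\shO_X(-k\Delta-H)$ gives $N^{-1}$ a flat logarithmic connection, whose residues are the coefficients of $\Delta+\frac1kH$ \cite[\S3]{EV}. Its local system $\mathbb{L}$ on $U'$ has finite order. The Deligne extension of $\mathbb{L}$ to $Y$, with residues in $[0,1)$, is $\pi^*N^{-1}(B)$. Let $\cW^{\ge0}$ be the Deligne extension of $\bV|_{U'}\otimes\mathbb{L}$ to $Y$, and set $\shG=\gr^F\cW^{\ge0}$. We work with two complexes of vector bundles in degrees $-n,\dots,0$:
\[
C:=\cH om\big(\Dol(\shG),\omega_Y\big),\qquad S:=\cH om\big(\Dol(\shE),\omega_X\otimes N\big).
\]
With $Q(\bV)=\bigoplus_pQ_p(\bV)$, we have $\cH^0S=Q(\bV)\otimes\omega_X\otimes N$.

The following variant of Saito's vanishing theorem is proved by the method of Esnault and Viehweg.

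\begin{lemma}\label{vanishing}
$\HH^i(Y,C)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\mathbb{K}$ be the dual of the local system $\mathbb{V}\otimes\mathbb{L}$ on $U'$. By Serre duality, \eqref{degeneration} and Poincar\'e duality,
\[
\dim\HH^i(Y,C)=\dim\HH^{n-i}\big(Y,\Dol(\shG)\big)=\dim H^{n+i}_c(U',\mathbb{K}).
\]
Let $j\colon U'\hookrightarrow Y$ be the inclusion, and $H_Y=\pi^{-1}(H)$. The monodromy of $\mathbb{K}$ around $H_Y$ is a scalar different from $1$. Since $D_Y$ has normal crossings, the K\"unneth formula shows that the derived direct image of $(j_!\mathbb{K})|_{Y\smallsetminus H_Y}$ to $Y$ has zero stalks along $H_Y$. Therefore
\[
H_c^{n+i}(U',\mathbb{K})\simeq H^{n+i}(Y\smallsetminus H_Y,j_!\mathbb{K})\simeq H^{n+i}\big(X\smallsetminus H,(\pi j)_!\mathbb{K}\big).
\]
The last group vanishes for $i>0$ by Artin's theorem, since $X\smallsetminus H$ is affine.
\end{proof}

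\noindent
{\bf Comparison with the complex on $X$.}
Fix an open neighborhood $X_0$ of $x$ which meets only the components of $D$ through $x$, and in which $x$ is the only zero of $\cJ(\Delta)$.

\begin{lemma}\label{comparison}
There is a morphism of complexes $C\to\pi^*S\otimes\shO_Y(K_{Y/X}-B)$ whose degree $0$ component is an isomorphism over $X_0$.
\end{lemma}

\begin{proof}
The residues of $\pi^*\cV^{\ge0}$ are non-negative integral combinations of the commuting residues of $\cV^{\ge0}$. They thus have non-negative eigenvalues, and they are nilpotent over $X_0$. By Lemma \ref{lattice},
\[
\pi^*\cV^{\ge0}\otimes\pi^*N^{-1}(B)\subseteq\cW^{\ge0},
\]
with equality over $X_0$. Both sides are filtered by subbundles, and the filtrations agree on $U'$. Hence the inclusion is filtered, and is a filtered isomorphism over $X_0$. Passing to the associated graded and using $\pi^*\Omega^1_X(\log D)\to\Omega^1_Y(\log D_Y)$, we get a morphism
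\[
\pi^*\Dol(\shE)\otimes\pi^*N^{-1}(B)\longrightarrow\Dol(\shG),
\]
which in degree $0$ is an isomorphism over $X_0$. Now apply $\cH om(-,\omega_Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
We begin with $s=1$. Let $G$ be the part of $B$ supported on $\pi^{-1}(x)$, taken with its multiplicities. Then $0\le G\le B$, and $K_{Y/X}-B+G$ is effective over $X_0$. Lemma \ref{comparison} gives a commutative square of complexes
\[
\begin{array}{ccc}
C&\longrightarrow&\pi^*S\otimes\shO_Y(K_{Y/X}-B)\\[2pt]
\downarrow&&\downarrow\\[2pt]
C(G)&\longrightarrow&\pi^*S\otimes\shO_Y(K_{Y/X}).
\end{array}
\]
By the projection formula and local vanishing \cite[Theorem 9.4.1]{Laz}, the functor $\derR\pi_*$ takes the right column to the natural map $S\otimes\cJ(\Delta)\to S$. Since $S$ has no terms in positive degrees, $\cH^0(S\otimes\cJ(\Delta))=\cH^0S\otimes\cJ(\Delta)$. The bottom row therefore induces a morphism
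\[
\varphi\colon R^0\pi_*C(G)\longrightarrow\cH^0S
\]
which sends the image of $R^0\pi_*C$ into $\cJ(\Delta)\cdot\cH^0S\subseteq\fm_x\cdot\cH^0S$.

Next, $\varphi$ is surjective over $X_0$. Indeed, a local section $\sigma$ of $S^0$ there pulls back to a section of $\pi^*S^0\otimes\shO_Y(K_{Y/X}-B+G)\simeq C^0(G)$. As $C^0(G)$ is the last term of $C(G)$, this defines a section of $R^0\pi_*C(G)$, and $\varphi$ sends it to the class of $\sigma$.

Let now $\zeta$ be a germ of $R^0\pi_*C(G)$ at $x$. The complex $C(G)/C$ is supported on $\pi^{-1}(x)$, so the image of $\zeta$ lies in
\[
\big(R^0\pi_*(C(G)/C)\big)_x=\HH^0\big(Y,C(G)/C\big).
\]
By Lemma \ref{vanishing}, this image lifts to some $\tilde\zeta\in\HH^0(Y,C(G))$. The germ $\tilde\zeta_x-\zeta$ comes from $R^0\pi_*C$. Hence the global section $\varphi(\tilde\zeta)$ of $\cH^0S$ is congruent to $\varphi(\zeta)$ modulo $\fm_x$. By Nakayama's lemma, $\cH^0S$ is generated by global sections at $x$.

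For arbitrary $s$, Lemma \ref{lattice} gives a filtered inclusion $(\cV^{\ge0})^{\otimes s}\subseteq(\cV^{\otimes s})^{\ge0}$, which is a filtered isomorphism over $X_0$. Taking the associated graded and dualizing, we obtain morphisms
\[
\big(\gr^F(\cV^{\otimes s})^{\ge0}\big)^\vee\longrightarrow(\shE^\vee)^{\otimes s}\longrightarrow Q_p(\bV)^{\otimes s}.
\]
The composition is surjective over $X_0$. By the Leibniz rule for the Higgs field of a tensor product, it factors through $Q(\bV^{\otimes s})$. We conclude by applying the case $s=1$ to $\bV^{\otimes s}$.
\end{proof}

\subsection{General case}\label{general}
Let $M$ again be an arbitrary mixed Hodge module. Its restriction to $U$ is an admissible variation $\bV$, possibly zero.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $x\in U_p\smallsetminus\Bp(L)$. By Proposition \ref{isolate}, the bundle $N=L^{n+1}$ isolates $x$, by means of some $\Delta$. Choose a composition of blow-ups $f\colon X'\to X$ with smooth centers over $X\smallsetminus U$, such that the complement of $j\colon U\hookrightarrow X'$ is a simple normal crossings divisor. Let $F$ be an effective exceptional divisor with $-F$ relatively ample. For small $\eps>0$, the divisor $f^*\Delta+\eps F$ shows that $f^*N$ isolates $x$. By Theorem \ref{lifting}, the sheaf $Q_p(\bV)^{\otimes s}\otimes\omega_{X'}\otimes f^*N$ on $X'$ is generated by global sections at $x$.

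Let $X^\circ\supseteq U$ be the open set over which $f$ is an isomorphism. Its complement in $X$ has codimension at least two. On $X^\circ$, the adjunction morphism $M\to j_*\bV$ and \eqref{kernel} give a morphism
\begin{equation}\label{compare}
K_p(M)|_{X^\circ}\longrightarrow Q_p(\bV)^\vee|_{X^\circ}\subseteq\shE_p|_{X^\circ},
\end{equation}
which is the natural identification over $U$. By transposition we obtain
\[
\big(Q_p(\bV)^{\otimes s}\otimes\omega_{X'}\otimes f^*N\big)|_{X^\circ}\longrightarrow\big((K_p(M)^{\otimes s})^\vee\otimes\omega_X\otimes N\big)|_{X^\circ}.
\]
This is an isomorphism over $U_p$, where $\theta_p$ has constant rank. The target is therefore generated at $x$ by sections defined on $X^\circ$. These extend to $X$ by reflexivity.
\end{proof}

\noindent
{\bf Sharpness.}
The constant Hodge module on $\PP^n$, with $L=\shO(1)$, shows that the exponent $n+1$ is optimal. The next two examples show that neither the boundary nor the locus where $\theta_p$ drops rank can be included in Theorem \ref{thm:A}, whatever fixed twist is used.

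\begin{example}
Let $X$ be a Kummer surface and $D\sim2N$ the sum of its sixteen exceptional curves. The associated double cover defines a rank one variation on $X\smallsetminus D$ with $\cV^{\ge0}=N^{-1}$. Here $Q_0(\bV)=K_0(j_*\bV)^\vee=N$, which has degree $-1$ on each component of $D$. In particular, unipotence is needed in Theorem \ref{thm:B}.
\end{example}

\begin{example}
We construct a pure variation on a projective fourfold $X=U$ for which some $K_p^\vee$ is locally free but not nef.

Let $W=\PP(\shO\oplus\shO(1)^{\oplus2})$ over $\PP^2$. The tautological bundle maps $W$ onto the cone over $\PP^2\times\PP^1$ in $\PP^6$. This map contracts a plane $P$ with $\omega_W|_P\simeq\shO(-1)$, and is an embedding elsewhere. A general projection gives $W\to\PP^5$, which is an immersion outside a set of codimension two.

Let $T$ be the product of five copies of a compact Shimura curve carrying a universal family of abelian surfaces with quaternionic multiplication. The Kodaira-Spencer map of the weight one variation on this curve is an isomorphism. For the exterior product of the five variations, $\theta_{-1}\colon\shE_{-1}\to\shE_0\otimes\Omega^1_T$ is then an isomorphism as well.

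Take a general $\mathrm{PGL}_6$-translate of a finite morphism $T\to\PP^5$, and let $X$ be a connected component of $W\times_{\PP^5}T$. It is smooth by Kleiman's theorem, finite over $W$, and \'etale over a neighborhood of $P$. The projection $g\colon X\to T$ is an immersion outside codimension two, and it contracts a plane $P'$ with $\omega_X|_{P'}\simeq\shO(-1)$. For the pulled-back variation,
\[
K_{-1}\simeq g^*\shE_0\otimes\ker(g^*\Omega^1_T\to\Omega^1_X)\simeq g^*(\shE_0\otimes\omega_T)\otimes\omega_X^{-1}.
\]
Thus $K_{-1}^\vee|_{P'}$ is a direct sum of copies of $\shO(-1)$.
\end{example}

\subsection{Harmonic bundles}\label{harmonic}
Recall that a Higgs bundle $(E,\theta)$ with a hermitian metric $h$ is harmonic if the sum of the Chern connection, $\theta$ and $\theta^*$ is flat. Duals and tensor products of harmonic bundles are harmonic. The counterpart of passing to the top cohomology sheaf is to solve an equation for $D''=\db+\theta$, and to keep only the $(n,0)$-component of the solution modulo the image of $\theta$.

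\noindent
{\bf An $L^2$ estimate.}
We use the following form of H\"ormander's estimate; see \cite[\S\S2--3]{DH}. Suppose that $\omega=i\partial\db\psi$ is a complete K\"ahler metric on an $n$-dimensional manifold, and give a harmonic bundle the metric $he^{-\psi}$. Simpson's K\"ahler identities yield $\Delta''=\Delta'+(k-n)$ on forms of total degree $k$. Hence every $D''$-closed $L^2$ form $f$ of degree $n+1$ can be written as $D''w$ with $\|w\|\le\|f\|$.

We combine this with the twisting argument of Berndtsson-Charpentier \cite{BC}. Recall that $L^2$ norms of $(n,0)$-forms do not depend on a K\"ahler metric.

\begin{lemma}\label{L2}
Let $(E,\theta,h)$ be a harmonic bundle on an $n$-dimensional Stein manifold $Y$. Let $q\colon E\to\shF$ be a quotient bundle with $q\circ\theta=0$, endowed with the quotient metric. Let $\psi,\chi$ be smooth real functions, $b\colon Y\to(0,1)$ a continuous function, and $\xi$ a continuous $(1,0)$-form, such that
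\[
i\partial\db\psi\ge i\,\xi\wedge\bar\xi+b^{-1}\,i\,\partial\chi\wedge\db\chi .
\]
Let $g$ be a locally bounded measurable $E$-valued $(n,0)$-form such that $f=\bar\xi\wedge g$ is smooth and $\db$-closed. Then there is an $\shF$-valued $(n,0)$-form $u$ with $\db u=q(f)$ and
\[
\int_Y(1-b)\,|u|^2e^{2\chi-\psi}\le\int_Y|g|^2e^{2\chi-\psi},
\]
provided that the right side is finite.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $Y$. On $Y_c=\{\rho<c\}$ put $\psi_\eps=\psi-\eps\log(c-\rho)$. Then $\omega=i\partial\db\psi_\eps$ is a complete K\"ahler metric on $Y_c$, and $\omega\ge i\partial\db\psi$. The form $f$ is $L^2$ since $|\xi|_\omega\le1$. It is $D''$-closed since it has type $(n,1)$.

Let $w$ be the solution of $D''w=f$ on $Y_c$ with least norm for the weight $e^{\chi-\psi_\eps}$; note that $\chi$ and $|\db\chi|_\omega$ are bounded on $Y_c$. Then $e^\chi w$ is orthogonal to $\ker D''$ for the weight $e^{-\psi_\eps}$. Thus $\|e^\chi w\|\le\|D''(e^\chi w)\|$, that is,
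\[
\int_{Y_c}|w|^2e^{2\chi-\psi_\eps}dV_\omega\le\int_{Y_c}|\bar\xi\wedge g+\db\chi\wedge w|^2e^{2\chi-\psi_\eps}dV_\omega .
\]
By hypothesis, the map $(a_1,a_2)\mapsto a_1\bar\xi+a_2b^{-1/2}\db\chi$ has norm at most $1$ at each point. We use this in bidegree $(n,1)$, and $|\db\chi|^2\le b$ in the other bidegrees, to get $|\bar\xi\wedge g+\db\chi\wedge w|^2\le|g|^2+b|w|^2$. Therefore
\[
\int_{Y_c}(1-b)\,|w^{n,0}|^2e^{2\chi-\psi_\eps}\le\int_{Y_c}|g|^2e^{2\chi-\psi_\eps}.
\]
The $(n,1)$-component of $D''w=f$ reads $\db w^{n,0}+\theta\wedge w^{n-1,1}=f$. Since $q\circ\theta=0$, the form $q(w^{n,0})$ solves $\db u=q(f)$ on $Y_c$. We conclude by taking weak limits as $\eps\to0$, and then as $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Lemma \ref{L2} applies to the quotient $q\colon E^\vee\to\shA^\vee|_U$. Note also that a locally $L^2$ section of $\shA^\vee$ which is holomorphic outside a hypersurface extends holomorphically. Indeed, away from codimension two, its values on local sections of $\shA$ are locally $L^2$ holomorphic functions, and $\shA^\vee$ is reflexive.

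(1) The hypotheses are inherited by $\shA^{\otimes s}$ and $E^{\otimes s}$, so we may take $s=1$. Let $x\in U\smallsetminus\Bp(L)$, and let $\Delta$ be given by Proposition \ref{isolate}. Then $L^{n+1}$ has a singular metric whose curvature current is the sum of $\Delta$ and a K\"ahler form. On a small affine neighborhood $Y\subseteq U$ of $x$, its weight is the function $\psi_0$ in the family
\[
\psi_\delta=\tfrac1k\log(|g_0|^2+\delta)+\varphi,\qquad\delta\ge0,
\]
where $g_0$ is an equation of an integral multiple $k\Delta$, and $\varphi$ is smooth and strictly plurisubharmonic.

Let $\tilde e$ be a holomorphic $E^\vee$-valued $n$-form near $x$. Let $\eta$ be a cut-off function, equal to $1$ near $x$, whose support contains no other zero of $\cJ(\Delta)$. Apply Lemma \ref{L2} to $f=\db\eta\wedge\tilde e$, with $\psi=\psi_\delta$ for $\delta>0$, $\chi=0$ and $b=1/2$. Here $\xi$ is a fixed small multiple of $\partial\eta$, and $g$ is the corresponding multiple of $\tilde e$ on $\Supp d\eta$ and zero elsewhere. Since $e^{-\psi_0}$ is integrable on $\Supp d\eta$, the estimate is uniform in $\delta$.

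A weak limit gives $u$ with $\db u=q(f)$ and $\int_Y|u|^2e^{-\psi_0}<\infty$. Near $x$ the form $u$ is holomorphic and $e^{-\psi_0}$ is not integrable, so $u(x)=0$. Thus $q(\eta\tilde e)-u$ is holomorphic on $Y$, with the prescribed value $q(\tilde e(x))$ at $x$. It is locally $L^2$ on $X$, and so extends to a global section of $\shA^\vee\otimes\omega_X\otimes L^{n+1}$.

(2) We use the auxiliary functions of B\l ocki \cite{Bl} and Guan-Zhou \cite{GZ}. For $y<0$, put $\kappa(y)=-\log(e^y-1-y)$. Direct computation gives
\[
\kappa'>0,\qquad\kappa''>0,\qquad\kappa'e^{-\kappa}=1-e^y,\qquad(\kappa'^2-\kappa'')e^{-\kappa}=e^y .
\]
For $T\gg0$, let $\lambda$ be a smooth convex function with $\lambda(y)=y$ for $y\ge-T$ and $\lambda'(y)=0$ for $y\le-T-1$. Then $\lambda(y)\ge y$ and $\int\lambda''=1$.

Let $Y$ be the complement in $\mathbb{B}$ of a hypersurface which contains $\mathbb{B}\smallsetminus U$ but not $0$. It is Stein. We identify sections with $(n,0)$-forms by means of $dz_1\wedge\dots\wedge dz_n$. Choose a holomorphic section $\tilde e$ of $E^\vee$ near $0$ with $q(\tilde e(0))=e$ and $|\tilde e(0)|=|e|$. For small $\delta>0$, the function $G=n\log\frac{|z|^2+\delta}{1+\delta}$ is smooth, negative and plurisubharmonic. With the derivatives of $\lambda$ evaluated at $G$, and those of $\kappa$ at $\lambda(G)$, set
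\[
\psi=G+\kappa(\lambda(G)),\qquad\chi=\log\kappa',\qquad b=\kappa''/\kappa'^2,
\]
\[
\xi=\sqrt{\kappa'\lambda''}\;\partial G,\qquad g=-\sqrt{\lambda''/\kappa'}\;\tilde e .
\]
Then $\bar\xi\wedge g=\db\big((1-\lambda')\tilde e\big)$, and
\[
i\partial\db\psi\ge(\kappa'\lambda''+\kappa''\lambda'^2)\,i\,\partial G\wedge\db G=i\,\xi\wedge\bar\xi+b^{-1}i\,\partial\chi\wedge\db\chi .
\]
Moreover $(1-b)e^{2\chi-\psi}=e^{\lambda(G)-G}\ge1$, and $|g|^2e^{2\chi-\psi}\le\lambda''e^{-G}|\tilde e|^2$.

Apply Lemma \ref{L2} and take a weak limit as $\delta\to0$. Writing now $G=\log|z|^{2n}$, we obtain $u_T$ such that $\sigma_T=(1-\lambda'(G))\,q(\tilde e)-u_T$ is holomorphic on $Y$, and
\[
\int_Y|u_T|^2e^{\lambda(G)-G}d\mu\le\int_{\mathbb{B}}\lambda''(G)\,e^{-G}|\tilde e|^2d\mu .
\]
Since $e^{-G}$ is not integrable at $0$, we have $\sigma_T(0)=e$. Since $\mu\{G<y\}=\mu(\mathbb{B})e^y$, the right side tends to $\mu(\mathbb{B})|e|^2$ as $T\to\infty$, while $(1-\lambda'(G))\,q(\tilde e)$ tends to $0$ in $L^2$. By Montel's theorem, a subsequence of the $\sigma_T$ converges on $Y$ to a holomorphic section $\sigma$ with $\sigma(0)=e$ and $\int_Y|\sigma|^2d\mu\le\mu(\mathbb{B})|e|^2$. It extends to $\mathbb{B}$ by the remark at the beginning of the proof.
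\end{proof}

\begin{thebibliography}{HPS}

\bibitem[BC]{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000).

\bibitem[Bl]{Bl} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa-Takegoshi extension theorem}, Invent. Math. 193 (2013).

\bibitem[Br1]{Br1} Y. Brunebarbe, \emph{Symmetric differentials and variations of Hodge structures}, J. Reine Angew. Math. 743 (2018).

\bibitem[Br2]{Br2} Y. Brunebarbe, \emph{Semi-positivity from Higgs bundles}, arXiv:1707.08495.

\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DH]{DH} Y. Deng and F. Hao, \emph{Vanishing theorem for tame harmonic bundles via $L^2$-cohomology}, arXiv:1912.02586.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

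\bibitem[FF]{FF} O. Fujino and T. Fujisawa, \emph{On the Kodaira dimension}, arXiv:2407.09210.

\bibitem[GZ]{GZ} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).

\bibitem[HPS]{HPS} C. Hacon, M. Popa and C. Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. 712 (2018).

\bibitem[JM]{JM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem[Kas]{Kas} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}, Publ. RIMS 22 (1986).

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{On a relative version of Fujita's freeness conjecture}, arXiv:math/0011219.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

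\bibitem[OAI]{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 23, 2026, \url{https://github.com/openai/math}.

\bibitem[Po]{Popa} M. Popa, \emph{Kodaira-Saito vanishing and applications}, arXiv:1407.3294.

\bibitem[PW]{PW} M. Popa and L. Wu, \emph{Weak positivity for Hodge modules}, Math. Res. Lett. 23 (2016), arXiv:1511.00290.

\bibitem[Sa]{Saito} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Sch]{Schnell} C. Schnell, \emph{Weak positivity via mixed Hodge modules}, arXiv:1401.5654.

\bibitem[SY]{SY} C. Schnell and R. Yang, \emph{Hodge modules and singular Hermitian metrics}, Math. Z. 303 (2023).

\bibitem[Wu]{Wu} L. Wu, \emph{Vanishing and injectivity for $\mathbb{R}$-Hodge modules and $\mathbb{R}$-divisors}, arXiv:1809.03469.

\bibitem[Zuo]{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira-Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).

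\end{thebibliography}

\end{document}
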